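\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\An}{\mathcal A}
\newcommand{\Rob}{\mathcal R}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[Centralizers of Anosov diffeomorphisms]{Centralizers of Anosov diffeomorphisms: robust triviality in the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any infranilmanifold, we show that the Anosov diffeomorphisms in a $C^1$-open and $C^\infty$-dense set commute with no bi-Lipschitz homeomorphism other than their own powers. On tori we give a criterion for this in terms of periodic orbits, and deduce the same result for volume-preserving and for symplectic Anosov diffeomorphisms.
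\end{abstract}

\maketitle

\section{Introduction and statement of results}

The twelfth problem on Smale's list \cite{Sm} concerns the symmetries of a dynamical system:
\begin{quote}\it Does a typical $C^r$ diffeomorphism of a closed manifold commute only with its own powers?\end{quote}
In its strongest form, the problem asks for an open and dense set of such diffeomorphisms. Kopell \cite{Ko} obtained this on the circle for $r\ge 2$. For $r=\infty$, Palis and Yoccoz \cite{PY1,PY2} obtained it within several classes of hyperbolic systems, among them the Anosov diffeomorphisms of tori. Fisher \cite{Fi} treated Axiom A surface diffeomorphisms without cycles for $r\ge2$.

For $r=1$ the answer depends on the meaning of ``typical.'' Togawa \cite{To} for Axiom A systems, and Bonatti, Crovisier and Wilkinson \cite{BCW2} in general, proved that trivial centralizer is a residual property. However, every manifold carries a $C^1$-open set in which uncountable centralizers are dense \cite{BCVW}. This led Bonatti, Crovisier and Wilkinson to ask for the interior of the set of $C^1$ diffeomorphisms with trivial centralizer \cite[Question 2]{BCW1}. Bakker and Fisher \cite{BF} showed that the interior is non-empty on $\T^2$, $\T^3$ and $\T^4$, by perturbing particular hyperbolic automorphisms whose centralizer is virtually cyclic.

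This article is about the following question, which Rocha and Varandas \cite{RV} posed after proving its residual version for transitive systems:
\begin{quote}\it Given $r\ge1$, does a $C^r$-open and dense set of Anosov diffeomorphisms have trivial centralizer?\end{quote}
We answer it affirmatively, for every $r$, on all infranilmanifolds. These are conjectured to be, up to homeomorphism, the only manifolds that support Anosov diffeomorphisms.

The difficulty lies in the openness. The homeomorphisms commuting with an Anosov diffeomorphism may form a large group: it can contain $\Z^k$, or $\GL(k,\Z)$, or infinitely many elements acting trivially on first homology. One can prevent any single element from being differentiable by an inequality between the eigenvalues at two periodic orbits. But any finite set of periodic points is fixed by a finite-index subgroup, so finitely many such inequalities do not suffice. The smooth linearizations on which \cite{PY1,PY2} rely are not available for $C^1$ maps. We therefore use inequalities between the Lyapunov exponents of certain non-atomic measures.

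\subsection{Notation and definitions}
Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold and $r\in\N\cup\{\infty\}$, $r\geq 1$. We write $\An^r(M)$ for the set of $C^r$ Anosov diffeomorphisms of $M$, and $TM=E^u_f\oplus E^s_f$ for the hyperbolic splitting of $f\in \An^1(M)$. If $\omega$ is a $C^\infty$ volume form or symplectic form, $\An^r_\omega(M)$ consists of the elements of $\An^r(M)$ that preserve $\omega$.

A \emph{nilmanifold} is a quotient $N/\Lambda$ of a simply connected nilpotent Lie group by a lattice. We say that $M$ is of \emph{infranil type} if some finite cover of $M$ is homeomorphic to a nilmanifold. This includes tori and infranilmanifolds with arbitrary smooth structures.

Let $Z^0(f)$ be the group of homeomorphisms of $M$ commuting with $f$, and let $Z(f)$ be the subgroup of bi-Lipschitz ones. Thus $Z(f)$ contains the centralizer of $f$ in every $\Diff^r(M)$. We say that $f$ has \emph{robustly trivial centralizer} if $Z(f')=\langle f'\rangle$ for every $f'$ in some neighborhood of $f$ in $\Diff^1(M)$. The Anosov diffeomorphisms with this property form a $C^1$-open set, which we denote by $\Rob(M)$.

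Finally, for $f\in\An^1(M)$ and a periodic orbit $O$ we set
\[\phi^u_f(x):=\log\big|\det\big(Df|_{E^u_f(x)}\big)\big|,\qquad \ell_f(O):=\sum_{x\in O}\phi^u_f(x),\]
and we write $\mu_O$ for the invariant probability measure on $O$.

\subsection{Statement of results}

\begin{thm}\label{thm:main}
Let $M$ be of infranil type. Then for every $1\le r\le\infty$ the set $\Rob(M)\cap\An^r(M)$ is $C^1$-open and $C^r$-dense in $\An^r(M)$.
\end{thm}

In particular, the set of $C^1$ diffeomorphisms of $\T^d$ with trivial centralizer has non-empty interior for every $d\ge2$, and every Anosov diffeomorphism of $\T^d$ lies in the closure of this interior.

On tori we can identify elements of $\Rob(M)$ from their periodic orbits.

\begin{thm}\label{thm:crit}
Let $f\in\An^2(\T^d)$. Suppose that the numbers $\ell_f(O)$, where $O$ ranges over the periodic orbits of $f$, are linearly independent over $\Q$. Then $f$ has robustly trivial centralizer.
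\end{thm}

This criterion can be met within the conservative categories.

\begin{thm}\label{thm:cons}
Let $\omega$ be a volume form or a symplectic form on $\T^d$. Then for every $1\le r\le\infty$ the set $\Rob(\T^d)\cap\An^r_\omega(\T^d)$ is $C^1$-open and $C^r$-dense in $\An^r_\omega(\T^d)$.
\end{thm}

Note that $Z(f)$ cannot be replaced by $Z^0(f)$ in these results: on a torus, $Z^0(f)$ always contains a conjugate of $-\id$. We do not treat Anosov diffeomorphisms on manifolds that are not of infranil type, should any exist, and we prove Theorems \ref{thm:crit} and \ref{thm:cons} only on tori.

The proof of Theorem \ref{thm:main} has two parts. In Section \ref{sec:rigid} we find countably many pairs of invariant measures with the following property: a continuous function that separates each pair is not even approximately preserved, modulo coboundaries, by any element of $Z^0(f)\smallsetminus\langle f\rangle$. Passing to affine maps of the linear model is classical, and is also the first step in \cite{PY2,BF}. The use of a singular equilibrium state to confine a group of symmetries to a virtually cyclic one appears in work of Brown \cite{Br}, for exactly invariant measures on $\T^2$. In Section \ref{sec:sep} we show that $\phi^u$ separates any given pair of distinct invariant measures after a $C^\infty$-small perturbation. This second part holds for every smooth transitive Anosov diffeomorphism.

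\section{Preliminaries}

We collect the standard facts that we need. General references are \cite{KH} and \cite{Bo}.

\subsection{Anosov diffeomorphisms}\label{sec:anosov}
Let $f\in\An^1(M)$ be transitive.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} There is a $C^1$-open neighborhood $\mathcal V\subset\An^1(M)$ of $f$, and for each $f'\in\mathcal V$ a homeomorphism $h_{f'}$, with
\[h_{f'}\circ f=f'\circ h_{f'}\qquad\text{and}\qquad d_{C^0}(h_{f'},\id)\le C\,d_{C^0}(f',f).\]
It is the only conjugacy near the identity. Both $h_{f'}$ and the splitting of $f'$ depend continuously on $f'$. Hence
\[\phi_{f'}:=\phi^u_{f'}\circ h_{f'}\]
defines a continuous map $\mathcal V\to C(M)$.

\item\label{A2} The measures $\mu_O$ are weak-$*$ dense among the $f$-invariant probability measures \cite{Sig}. Given $\epsilon>0$, for all large $n$ the fixed points of $f^n$ are $\epsilon$-dense, and there is an orbit of least period $n$.

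\item\label{A3} If $f$ is $C^2$, then $E^u$ and $E^s$ are H\"older continuous. Moreover there is an invariant probability measure $m^+$, the SRB measure, such that the forward orbit of Lebesgue-almost every point of \emph{every} unstable leaf equidistributes to $m^+$.
\end{enumerate}
The last assertion follows from the corresponding statement for volume \cite{Bo} and the absolute continuity of the stable holonomies.

\subsection{The algebraic model}\label{sec:model}
Let $M$ be of infranil type and let $f\in\An^1(M)$. Choose a finite cover of $M$ that is homeomorphic to a nilmanifold and corresponds to a characteristic subgroup of $\pi_1(M)$. If $M=\T^d$, take the trivial cover. Every homeomorphism of $M$ lifts to this cover, and the lifts normalize the finite deck group $F$.

By the theorem of Franks and Manning \cite{Fr,Ma}, an Anosov diffeomorphism of a nilmanifold is topologically conjugate to a hyperbolic automorphism. This holds for any smooth structure; see \cite[Section 2]{FKS}. We thus obtain a nilmanifold $X=N/\Lambda$, a hyperbolic automorphism $A$ of $X$, and a covering map $\pi\colon X\to M$ with deck group $F$ such that
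\[\pi\circ A=f\circ\pi.\]
In particular $f$ is transitive. When $M=\T^d$ the conjugacy $\pi$ is H\"older continuous.

If $A^{q_0}$ centralizes $F$ and $q$ is a positive multiple of $q_0|F|$, then $(Ak)^q=A^q$ for all $k\in F$. Fix such a $q$, large enough that \eqref{eq:five} below holds, and set
\[L:=A^q.\]
Let $G$ be the group of all lifts to $X$ of elements of $Z^0(f)$. If $g\in G$ then $gAg^{-1}\in AF$, so $g$ commutes with $L$. A homeomorphism commuting with a hyperbolic automorphism of a nilmanifold is affine \cite{Wa}. Hence $G$ consists of affine maps, and those fixing the identity coset are automorphisms.

For an $L$-invariant signed measure $\mu$ on $X$, define an $f$-invariant signed measure on $M$ by
\[\Pi\mu:=\frac1q\sum_{i=0}^{q-1}f^i_*\pi_*\mu.\]
Let $\mathcal E=\{kA^i\mid k\in F,\ 0\le i<q\}\subset G$. Then $\sum_{e\in\mathcal E}e_*\mu$ is the unique $F$-invariant measure that projects to $q|F|\,\Pi\mu$. So for $L$-invariant probability measures $\mu$ and $\mu'$,
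\begin{equation}\label{eq:ac}
\Pi\mu=\Pi\mu'\quad\Longrightarrow\quad \mu\ll\sum_{e\in\mathcal E}e_*\mu'.
\end{equation}

Let $N=N_1\supset N_2\supset\dots\supset N_{c+1}=\{e\}$ be the lower central series, and write $X_j=N/N_{j+1}\Lambda$. Then $X_c=X$, and $X_j\to X_{j-1}$ is a principal bundle whose group is the torus
\[T_j=N_j/N_{j+1}(N_j\cap\Lambda).\]
We write $T_j$ additively and denote its action by $t\cdot x$. We have $X_1=T_1$, and we write $\pr\colon X_j\to T_1$ for the projection. Affine maps of $X$ descend to each $X_j$, and $L$ induces a hyperbolic automorphism of each $T_j$. We use the same letter for a map and for the maps it induces.

Haar probability measures are denoted by $m$, with a subscript when needed. For a probability measure $\rho$ on $X_j$, let $\widetilde\rho$ be the unique $N_{j+1}$-invariant measure on $X$ that projects to $\rho$. The map $\rho\mapsto\widetilde\rho$ is weak-$*$ continuous and commutes with automorphisms.

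\subsection{Riesz products}\label{sec:riesz}
Identify $T_1$ with $\R^{d_1}/\Z^{d_1}$, and for $\chi\in\Z^{d_1}$ write $e_\chi(x)=e^{2\pi i\langle\chi,x\rangle}$. Let $S$ be the transpose of the matrix of $L$ on $T_1$, so that $e_\chi\circ L=e_{S\chi}$. Write $v=v^u+v^s$ for the decomposition of $v\in\R^{d_1}$ along the unstable and stable subspaces of $S$. Since $q$ is large,
\begin{equation}\label{eq:five}
|Sv^u|\ge5|v^u|\qquad\text{and}\qquad|S^{-1}v^s|\ge5|v^s|.
\end{equation}
If $\chi\in\Z^{d_1}\smallsetminus\{0\}$, then $S^k\chi$ stays away from $0$, so both $\chi^u$ and $\chi^s$ are non-zero. Set
\[\|v\|:=\max\{|v^u|,|v^s|\},\qquad[\chi]:=\min_{k\in\Z}\|S^k\chi\|.\]

\begin{claim}\label{clm:lac}
Let $\chi\in\Z^{d_1}\smallsetminus\{0\}$ and let $\epsilon_a,\dots,\epsilon_b\in\{0,\pm1,\pm2\}$ with $\epsilon_a\epsilon_b\ne0$. Then
\[\Big\|\sum_{k=a}^b\epsilon_kS^k\chi\Big\|\ge\tfrac12[\chi].\]
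\end{claim}
\begin{proof}
We have $2\sum_{i\ge1}5^{-i}=\frac12$. By \eqref{eq:five}, the unstable component of the sum has length at least $\frac12|S^b\chi^u|$. Likewise the stable component has length at least $\frac12|S^a\chi^s|\ge\frac12|S^b\chi^s|$.
\end{proof}

For $\chi\ne0$ and $z\in\mathbb C$ with $|z|<1$ we form the classical \emph{Riesz product} (see \cite[Chapter V]{Zy})
\[\nu_{\chi,z}:=\lim_{K\to\infty}\ \prod_{|k|\le K}\big(1+\operatorname{Re}(z\,e_{S^k\chi})\big)\,m_{T_1}.\]
By Claim \ref{clm:lac}, the finite sums $\sum\epsilon_kS^k\chi$ with $\epsilon_k\in\{0,\pm1\}$ are pairwise distinct. Expanding the product, we see that each partial product is a probability measure and that each Fourier coefficient is eventually independent of $K$. So the limit exists and is $L$-invariant. It has two further properties.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $z\ne0$, then $\nu_{\chi,z}$ is not absolutely continuous.
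\item\label{R2} If $B_n\in\GL(d_1,\Z)$ commute with $L$ and $[B_n^t\chi]\to\infty$, then $(B_n^{-1})_*\nu_{\chi,z}\to m_{T_1}$.
\end{enumerate}
For \ref{R1}, note that $\int e_\chi\,d\nu_{\chi,z}=\bar z/2\neq0$ and that $m_{T_1}$ is ergodic. For \ref{R2}, we have $(B_n^{-1})_*\nu_{\chi,z}=\nu_{B_n^t\chi,z}$. By Claim \ref{clm:lac}, the Fourier coefficients of this measure vanish at all frequencies $\xi$ with $0<\|\xi\|<\frac12[B_n^t\chi]$.

\subsection{Covariance}\label{sec:cov}
This subsection is used only for Theorem \ref{thm:crit}. Suppose $X=\T^d$. For H\"older continuous functions $\psi_1,\psi_2$ let
\[\Cov(\psi_1,\psi_2):=\sum_{k\in\Z}\Big(\int\psi_1\cdot(\psi_2\circ L^k)\,dm-\int\psi_1\,dm\int\psi_2\,dm\Big).\]
We use the following facts; see \cite{Sin} and \cite[Chapters 5 and 7]{Ru}.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The form $\Cov$ is continuous on each H\"older space $C^\alpha(\T^d)$. If $\psi$ is real, $\int\psi\,dm=0$ and $\Cov(\psi,\psi)=0$, then $\psi=u\circ L-u$ for a continuous function $u$.
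\item\label{C2} For real H\"older $\psi$, the normalizations of the measures $\exp\big(\sum_{|k|\le K}\psi\circ L^k\big)\,m$ converge to the equilibrium state $\mu_\psi$. If $t\mapsto\psi_t$ is an analytic curve in $C^\alpha(\T^d)$ with $\psi_0=0$, then for every H\"older $\Phi$
\[\frac{d}{dt}\Big|_{t=0}\int\Phi\,d\mu_{\psi_t}=\Cov(\Phi,\dot\psi_0).\]
\end{enumerate}
Taking $\psi_t=\log(1+t\operatorname{Re}(ze_\chi))$ we have $\mu_{\psi_t}=\nu_{\chi,tz}$, whence
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\Big|_{t=0}\int\Phi\,d\nu_{\chi,tz}=\Cov\big(\Phi,\operatorname{Re}(ze_\chi)\big).
\end{equation}

\section{Rigidity of potentials}\label{sec:rigid}

Fix $M$ of infranil type and $f\in\An^1(M)$, and keep the notation of Section \ref{sec:model}. For $\phi\in C(M)$ and $g\in Z^0(f)$ define
\[|g|_\phi:=\sup_\mu\Big|\int\phi\,d(g_*\mu)-\int\phi\,d\mu\Big|,\]
where $\mu$ ranges over the $f$-invariant probability measures. Since $Z^0(f)$ permutes these measures,
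\[|gg'|_\phi\le|g|_\phi+|g'|_\phi,\qquad|g^{-1}|_\phi=|g|_\phi,\qquad|gf|_\phi=|g|_\phi.\]
Moreover, uniformly in $g$,
\begin{equation}\label{eq:unif}
|g|_\phi\le|g|_{\phi'}+2\|\phi-\phi'\|_{C^0}.
\end{equation}
We call $\phi$ \emph{rigid} if, for some $\epsilon>0$, the set $\{g\in Z^0(f)\mid|g|_\phi<\epsilon\}$ equals $\langle f\rangle$. We call $\phi$ \emph{virtually rigid} if, for some $\epsilon>0$, this set meets only finitely many cosets of $\langle f\rangle$. Both notions are invariant under topological conjugacy.

The main result of this section is the following.

\begin{prop}\label{prop:rigid}
There is a countable set $\mathcal S$ of non-zero $f$-invariant signed measures of total mass zero with the following property: if $\phi\in C(M)$ and $\int\phi\,d\sigma\ne0$ for every $\sigma\in\mathcal S$, then $\phi$ is rigid.
\end{prop}

\subsection{Rigid potentials and centralizers}
We first explain the relevance of rigidity, and then reduce Proposition \ref{prop:rigid} to a statement about each level of the tower $X_c\to\dots\to X_1$.

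\begin{claim}\label{clm:robust}
If $\phi^u_f$ is rigid, then $f\in\Rob(M)$.
\end{claim}
\begin{proof}
Let $f'\in\mathcal V$ and $g'\in Z(f')$. Let $O$ be an $f'$-orbit of period $n$, let $x\in O$, and let $D$ be a small neighborhood of $x$ in its local unstable manifold. The sets $(f')^{-nk}D$ shrink to $x$ and $\phi^u_{f'}$ is continuous, so
\[\lim_{k\to\infty}-\frac1k\log\operatorname{vol}\big((f')^{-nk}D\big)=\ell_{f'}(O).\]
Now $g'D$ is a neighborhood of $g'(x)$ in its local unstable manifold. As $g'$ is bi-Lipschitz, the volumes of $(f')^{-nk}D$ and of $g'((f')^{-nk}D)=(f')^{-nk}(g'D)$ agree up to a bounded factor. Hence $\ell_{f'}(g'O)=\ell_{f'}(O)$.

Set $g=h_{f'}^{-1}g'h_{f'}\in Z^0(f)$. By the above and \ref{A2}, we have $|g|_{\phi_{f'}}=0$. Then \eqref{eq:unif} gives
\[|g|_{\phi^u_f}\le2\|\phi^u_f-\phi_{f'}\|_{C^0}.\]
The right-hand side does not depend on $g'$, and by \ref{A1} it tends to $0$ as $f'\to f$ in the $C^1$ topology. So for all $f'$ near $f$ we obtain $g\in\langle f\rangle$, that is, $g'\in\langle f'\rangle$.
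\end{proof}

\begin{claim}\label{clm:finite}
If $\phi$ is virtually rigid and the numbers $\int\phi\,d\mu_O$ are pairwise distinct, then $\phi$ is rigid.
\end{claim}
\begin{proof}
The function $|\cdot|_\phi$ is constant on cosets of $\langle f\rangle$. So for small $\epsilon$ the set $\{|g|_\phi<\epsilon\}$ equals the group $K=\{|g|_\phi=0\}$, and $\langle f\rangle$ has finite index in $K$.

Let $g\in K$. Then $g$ preserves each periodic orbit, and so acts on it as a power of $f$. We could now quote \cite{RV}, but the finite index permits a short argument. We have $g^k=f^l$ for some $k\ge1$ and $l\in\Z$. By \ref{A2} there is an orbit whose least period $n$ is divisible by $k$. If $g=f^a$ on this orbit, then $ka\equiv l \pmod n$, so $k$ divides $l$. Thus $g_0=gf^{-l/k}$ satisfies $g_0^k=\id$. It follows that $g_0$ is the identity on every orbit whose period is prime to $k$. These orbits are dense by \ref{A2}, so $g_0=\id$.
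\end{proof}

For $g\in G$, let $|g|_\phi$ denote the value of $|\cdot|_\phi$ at the map of $M$ covered by $g$. Set
\begin{equation}\label{eq:Phi}
\Phi:=\frac1q\sum_{i=0}^{q-1}\phi\circ f^i\circ\pi,\qquad\text{so that}\qquad\int\Phi\,d\mu=\int\phi\,d\,\Pi\mu.
\end{equation}
The map $\Pi$ intertwines the actions of $G$ and $Z^0(f)$. Hence, for $g_n\in G$ and $L$-invariant probability measures $\mu,\mu'$ on $X$,
\begin{equation}\label{eq:limit}
|g_n|_\phi\to0\ \text{ and }\ (g_n)_*\mu\to\mu'\quad\Longrightarrow\quad\int\Phi\,d\mu=\int\Phi\,d\mu'.
\end{equation}

Let $G_0\subset G$ be the stabilizer of the identity coset. It has finite index, since $G$ permutes the finitely many fixed points of $L$. For $1\le j\le c$, let $G_j$ be the group of elements of $G_0$ that act on $X_j$ as a power of $L$. Then
\[G\supset G_0\supset G_1\supset\dots\supset G_c=\langle L\rangle.\]
We consider the following condition on $\phi$:
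\begin{itemize}
\item[$(*_j)$] there is no sequence $g_n\in G_{j-1}$, lying in pairwise distinct cosets of $G_j$, with $|g_n|_\phi\to0$.
\end{itemize}

\begin{claim}\label{clm:tower}
If $(*_j)$ holds for all $1\le j\le c$, then $\phi$ is virtually rigid.
\end{claim}
\begin{proof}
Write $U(\epsilon)=\{g\in G\mid|g|_\phi<\epsilon\}$. By hypothesis there is an $\epsilon>0$ such that, for each $j$, the set $U(2\epsilon)\cap G_{j-1}$ meets finitely many cosets of $G_j$. We show by induction that $U(\epsilon)$ meets finitely many left cosets of $G_j$. This is clear for $j=0$. For $j\geq 1$ and $g\in U(\epsilon)$ we have
\[U(\epsilon)\cap gG_{j-1}\subset g\,\big(U(2\epsilon)\cap G_{j-1}\big),\]
which gives the inductive step. The case $j=c$ proves the claim.
\end{proof}

\subsection{Symmetries of the base torus}
The next claim shows that \ref{R2} applies to most frequencies.

\begin{claim}\label{clm:escape}
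Let $B_n\in\GL(d_1,\Z)$ commute with $L$ and be pairwise distinct modulo $\langle L\rangle$. After passing to a subsequence, there are proper, rational, $S$-invariant subspaces $V_1,\dots,V_b$ of $\R^{d_1}$, with $b\geq 1$, such that
\[[B_n^t\chi]\to\infty\qquad\text{for every }\chi\in\Z^{d_1}\smallsetminus(V_1\cup\dots\cup V_b).\]
\end{claim}
\begin{proof}
By a diagonal argument we may assume that for each non-zero $\chi\in\Z^{d_1}$, either $[B_n^t\chi]\to\infty$, or there are integers $k_n(\chi)$ and a non-zero $v(\chi)\in\Z^{d_1}$ with
\[B_n^t\chi=S^{k_n(\chi)}v(\chi)\qquad\text{for all large }n.\]
In the second case we call $\chi$ \emph{tame}. Since $S$ has no non-zero periodic vectors, $k_n(\chi)$ is determined, for large $n$, up to an additive constant. We may further assume that for any two tame vectors, $k_n(\chi)-k_n(\chi')$ either is eventually constant, or tends to $+\infty$, or tends to $-\infty$. In the first case we call $\chi$ and $\chi'$ \emph{equivalent}.

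An equivalence class, together with $0$, contains every integer vector that is a rational linear combination of its elements. It is $S$-invariant because $B_n^t$ commutes with $S$. It is therefore the set of integer points of a rational $S$-invariant subspace $V$. If $V$ were all of $\R^{d_1}$, then for $\chi$ in the class the matrices $S^{-k_n(\chi)}B_n^t$ would be eventually constant, contrary to hypothesis. So $V$ is proper.

It remains to see that there are finitely many classes. Otherwise some pairwise inequivalent tame vectors are linearly dependent. Replacing them by integer multiples, we find pairwise inequivalent tame vectors with $\chi_1+\dots+\chi_p=0$. Order them so that $k_n(\chi_p)-k_n(\chi_i)\to+\infty$ for $i<p$. Apply $S^{-k_n(\chi_p)}B_n^t$, take unstable components, and let $n\to\infty$. We obtain $v(\chi_p)^u=0$, which is impossible for a non-zero integer vector.

If there are no tame vectors we take $b=1$ and $V_1=\{0\}$.
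\end{proof}

\subsection{Symmetries of the fibers}
For $j\ge2$ we need a measure on $X_j$ that is uniform in the base and as concentrated as possible in the fibers.

\begin{claim}\label{clm:section}
For each $j$ there is a Borel map $\iota_j\colon T_1\to X_j$ with $\pr\circ\iota_j=\id$ and $\iota_j\circ L=L\circ\iota_j$.
\end{claim}
\begin{proof}
Take $\iota_1=\id$. Given $\iota_{j-1}$, choose any Borel lift $\iota\colon T_1\to X_j$ of it. Then $L\iota(y)=\beta(y)\cdot\iota(Ly)$ for a Borel map $\beta\colon T_1\to T_j$. Lift $\beta$ to a bounded Borel map into the Lie algebra of $T_j$, with stable and unstable components $\beta^s$ and $\beta^u$. The series
\[w(y)=\sum_{k\ge0}L^k\beta^s(L^{-k-1}y)-\sum_{k\ge0}L^{-k-1}\beta^u(L^ky)\]
converge, and the image of $w$ in $T_j$ satisfies $w(Ly)=Lw(y)+\beta(y)$. So $\iota_j(y):=w(y)\cdot\iota(y)$ is equivariant.
\end{proof}

Fix such maps and let $\rho_j=(\iota_j)_*m_{T_1}$. For an $L$-invariant subtorus $H\subset T_j$ let
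\[\rho_j^H:=\int_H t_*\rho_j\,dm_H(t).\]
Both measures are $L$-invariant.

\begin{claim}\label{clm:fiber}
Let $j\ge2$ and suppose that $(*_j)$ fails. Then there is an $L$-invariant subtorus $H\subset T_j$ of positive dimension with
\[\int\Phi\,d\widetilde{\rho_j}=\int\Phi\,d\widetilde{\rho_j^H}.\]
\end{claim}
\begin{proof}
Let $g_n$ be a sequence violating $(*_j)$. Multiplying by powers of $L$, we may assume that each $g_n$ is the identity on $X_{j-1}$, and hence on $N/N_j$. On $N/N_{j+1}$, the map $x\mapsto g_n(x)x^{-1}$ then takes values in the central subgroup $N_j/N_{j+1}$. It is therefore a homomorphism, it factors through $N/N_2$, and it takes lattice points to lattice points. We obtain homomorphisms $u_n\colon T_1\to T_j$ with
\[g_n(x)=u_n(\pr\,x)\cdot x\qquad\text{for all }x\in X_j.\]
They commute with $L$. They are pairwise distinct, because the $g_n$ lie in distinct cosets of $G_j$.

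Pass to a subsequence so that, for each character $\chi$ of $T_j$, the sequence $\chi\circ u_n$ either is eventually constant or tends to infinity in the dual group of $T_1$. Let $\Theta$ be the group of characters of the first kind. It is $L$-invariant, and it contains any character that has a non-zero multiple in $\Theta$. It is a proper subgroup, since the $u_n$ are distinct and the dual of $T_j$ is finitely generated. So the annihilator $H$ of $\Theta$ is an $L$-invariant subtorus of positive dimension.

Choose $n'=n'(n)\ge n$ growing so quickly that $v_n:=u_{n'}-u_n$ satisfies $\chi\circ v_n\to\infty$ for every $\chi\notin\Theta$. For $\chi\in\Theta$, the character $\chi\circ v_n$ is eventually trivial. The element $\gamma_n=g_n^{-1}g_{n'}$ acts on $X_j$ by $x\mapsto v_n(\pr\,x)\cdot x$, and $|\gamma_n|_\phi\to0$.

Let $\psi\in C(X_j)$ satisfy $\psi(t\cdot x)=\chi(t)\psi(x)$ for all $t\in T_j$. Then
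\[\int\psi\,d(\gamma_n)_*\rho_j=\int_{T_1}\chi(v_n(y))\,\psi(\iota_j(y))\,dm(y).\]
If $\chi\in\Theta$, this eventually equals $\int\psi\,d\rho_j$. If $\chi\notin\Theta$, it tends to $0$ by the Riemann--Lebesgue lemma. In both cases the limit is $\int\psi\,d\rho_j^H$. Such functions $\psi$ span a dense subspace of $C(X_j)$, so $(\gamma_n)_*\rho_j\to\rho_j^H$. The claim follows by lifting to $X$ and applying \eqref{eq:limit}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
Let $\mathcal S$ consist of the following signed measures:
\begin{enumerate}[label=(\roman*)]
\item $\mu_O-\mu_{O'}$, for distinct periodic orbits $O$ and $O'$ of $f$;
\item $\Pi\widetilde{\nu_{\chi,1/2}}-\Pi m_X$, for $\chi\in\Z^{d_1}\smallsetminus\{0\}$;
\item $\Pi\widetilde{\rho_j^H}-\Pi\widetilde{\rho_j}$, for $2\le j\le c$ and $H\subset T_j$ an $L$-invariant subtorus of positive dimension.
\end{enumerate}
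This set is countable, and its elements are $f$-invariant with total mass zero.

We check that they are non-zero. This is clear for (i). If a measure in (ii) vanished, then \eqref{eq:ac} would give $\widetilde{\nu_{\chi,1/2}}\ll m_X$, since affine maps preserve $m_X$. Projecting to $T_1$ would contradict \ref{R1}. If a measure in (iii) vanished, then \eqref{eq:ac}, projected to $X_j$, would give
\[\rho_j^H\ll\sum_{e\in\mathcal E}e_*\rho_j.\]
The right-hand side is carried by the Borel set $\bigcup_{e\in\mathcal E}e(\iota_j(T_1))$, which meets each fiber of $\pr$ in a finite set. But $H$ is infinite and acts freely, preserving these fibers, so this set is $\rho_j^H$-null. This is a contradiction.

Now suppose $\int\phi\,d\sigma\ne0$ for all $\sigma\in\mathcal S$. By Claim \ref{clm:fiber} and (iii), condition $(*_j)$ holds for $j\ge2$.

Suppose that a sequence $g_n$ violates $(*_1)$. The induced automorphisms $B_n$ of $T_1$ satisfy the hypotheses of Claim \ref{clm:escape}. Finitely many proper subspaces do not cover $\Z^{d_1}$, so along a subsequence $[B_n^t\chi]\to\infty$ for some $\chi$. By \ref{R2},
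\[(g_n^{-1})_*\widetilde{\nu_{\chi,1/2}}\to m_X.\]
Then \eqref{eq:limit} shows that $\phi$ has integral zero against a measure in (ii), a contradiction. So $(*_1)$ holds as well.

By Claim \ref{clm:tower}, $\phi$ is virtually rigid. By (i) and Claim \ref{clm:finite}, it is rigid. \qed

\section{Separation of invariant measures}\label{sec:sep}

The exponents of a periodic orbit can be changed by a perturbation that leaves the orbit in place. The measures in (ii) and (iii) above are non-atomic, and they move with the conjugacy when $f$ is perturbed. We show that they can nevertheless be separated. In this section $M$ is arbitrary, and $\phi_{f'}$ is as in \ref{A1}.

\begin{prop}\label{prop:sep}
Let $f\in\An^\infty(M)$ be transitive, and let $\sigma$ be an $f$-invariant finite signed measure with $\sigma(M)=0$. Suppose that
\[f'\mapsto\int\phi_{f'}\,d\sigma\]
is constant on a neighborhood of $f$ in $\Diff^\infty(M)$. Then $\sigma=0$.
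\end{prop}

We fix $f$ and $\sigma$ as in the proposition. We will show that $\sigma$ is absolutely continuous along unstable leaves, which forces it to be a multiple of the SRB measure. Let $P\colon TM\to E^u$ be the projection along $E^s$.

\subsection{The first variation}

\begin{claim}\label{clm:var}
For every smooth vector field $Y$ there is a finite signed measure $\kappa_Y$, supported in the support of $Y$, such that
\begin{equation}\label{eq:div}
\int d\psi(PY)\,d\sigma=\int\psi\,d\kappa_Y\qquad\text{for all }\psi\in C^\infty(M).
\end{equation}
\end{claim}
\begin{proof}
Let $Y^t$ be the flow of $Y$, and set $f_t=Y^t\circ f$ and $h_t=h_{f_t}$. In this proof, $C$ and the constants implied by $O(\cdot)$ are independent of $Y$. Terms written $o(\cdot)$ are uniform on $M$ as $t\to0$, but may depend on $Y$.

By \ref{A1} we have $d(h_tx,x)\le C|t|\,\|Y\|_{C^0}$. Let $\tau_t(x)\colon T_xM\to T_{h_tx}M$ be parallel transport along the shortest geodesic. Consider the linear cocycle over $f$ given by
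\[D_t(x):=\tau_t(fx)^{-1}\circ Df_t(h_tx)\circ\tau_t(x).\]
Up to parallel transport, $DY^t=I+t\nabla Y+o(t)$, and $Df(h_tx)$ differs from $Df(x)$ by $O(d(h_tx,x))$. Therefore
\[D_t(x)=\big(I+R_t(fx)\big)Df(x),\qquad R_t=t\nabla Y+O\big(|t|\,\|Y\|_{C^0}\big)+o(t).\]

The bundle $E_t(x)=\tau_t(x)^{-1}E^u_{f_t}(h_tx)$ is $D_t$-invariant, and $\phi_{f_t}=\log|\det(D_t|_{E_t})|$. By \ref{A1}, $E_t$ is the graph of a continuous bundle map $\Gamma_t\colon E^u\to E^s$ with $\|\Gamma_t\|=o(1)$. Identifying $E_t$ with $E^u$ by means of $P$ changes the logarithm of the determinant by the coboundary of a continuous function. After this identification, $D_t(x)|_{E_t}$ becomes the map
\[v\mapsto PD_t(x)(v+\Gamma_tv)=\big(I+PR_t(fx)\big)Df(x)v+o(t)|v|,\qquad v\in E^u(x).\]
Here we used $P\,Df\,\Gamma_t=0$. So, modulo a continuous coboundary,
\[\phi_{f_t}=\phi_f+t\tr(P\nabla Y)\circ f+O\big(|t|\,\|Y\|_{C^0}\big)+o(t).\]
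Integrate against the invariant measure $\sigma$, divide by $t$, and let $t\to0$. Since $\int\phi_{f_t}\,d\sigma$ is constant, we obtain
\[\Big|\int\tr(P\nabla Y)\,d\sigma\Big|\le C\|Y\|_{C^0}\qquad\text{for all smooth }Y.\]

Now fix $Y$ and apply this to $\psi Y$. We have
\[\tr\big(P\nabla(\psi Y)\big)=d\psi(PY)+\psi\tr(P\nabla Y).\]
Hence the functional $\psi\mapsto\int d\psi(PY)\,d\sigma$ is bounded for the $C^0$ norm, and the Riesz representation theorem gives $\kappa_Y$.
\end{proof}

\subsection{Restriction to unstable plaques}
Fix $x_0\in M$ and write $k=\dim E^u$. Choose smooth coordinates $(a,b)\in\R^k\times\R^{\dim M-k}$ centered at $x_0$ in which $E^u(x_0)$ and $E^s(x_0)$ are the two factors. Let $Q'$ be a small open foliation box for the unstable foliation around $x_0$, whose plaques are graphs of slope at most $1$ over a common ball in $\R^k$. Let $Q$ be an open neighborhood of $x_0$ with $\overline Q\subset Q'$.

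The unstable foliation need not be $C^1$, so we cannot directly insert functions that are constant on plaques into \eqref{eq:div}. We approximate them using the dynamics.

\begin{claim}\label{clm:plaque}
Let $\theta\in C(Q')$ be constant on plaques, and let $Y$ be supported in $Q$. Then
\[\int\theta\,d\psi(PY)\,d\sigma=\int\theta\psi\,d\kappa_Y\qquad\text{for all }\psi\in C^\infty(M).\]
\end{claim}
\begin{proof}
Cover $M$ by finitely many small open sets $U_i$, with points $x_i\in U_i$ and a subordinate smooth partition of unity $\{\xi_i\}$. Sliding along local stable manifolds defines continuous maps $r_i\colon U_i\to W^u_{\mathrm{loc}}(x_i)$. There are $C>0$ and $\lambda<1$ with $d(f^nx,f^nr_ix)\le C\lambda^n$ and $\|Df^{-n}|_{E^u}\|\le C\lambda^n$ for all $n\geq 0$.

Let $\mathcal C$ be a connected component of the open set $Q\cap f^n(U_i)$. The continuous map $f^nr_if^{-n}$ takes values in a single unstable leaf and moves points by at most $C\lambda^n$. For large $n$ it therefore takes $\mathcal C$ into a single plaque of $Q'$. Since $\theta$ is uniformly continuous near $\overline Q$, the oscillation of $\theta$ on $\mathcal C$ tends to $0$ as $n\to\infty$, uniformly in $i$ and $\mathcal C$.

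Let $\theta_{n,i}$ be a locally constant function on $Q\cap f^n(U_i)$ that equals, on each component, one of the values taken there by $\theta$. Then
\[\theta_n:=\sum_i(\xi_i\circ f^{-n})\,\theta_{n,i}\]
is a smooth function on $Q$, and $\theta_n\to\theta$ uniformly. Only the factors $\xi_i\circ f^{-n}$ contribute to its derivative, so $\|d\theta_n|_{E^u}\|\le C'\lambda^n$. Apply \eqref{eq:div} to $\theta_n\psi$, multiplied by a cutoff that is supported in $Q$ and equals $1$ near the support of $Y$. We get
\[\int\theta_n\,d\psi(PY)\,d\sigma+\int\psi\,d\theta_n(PY)\,d\sigma=\int\theta_n\psi\,d\kappa_Y.\]
The claim follows on letting $n\to\infty$.
\end{proof}

On each plaque we will use the following regularity statement. It is an elementary special case of a theorem of De Philippis and Rindler \cite{DR}.

\begin{claim}\label{clm:elliptic}
Let $\mathsf P$ be an $\alpha$-H\"older field of $k\times k$ matrices on $\R^k$, where $0<\alpha\le1$, with $\|\mathsf P-I\|\le\frac12$. Let $\eta$ be a finite signed measure and $\kappa$ a finite $\R^k$-valued measure, both compactly supported. Suppose that
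\[\int\mathsf P\nabla\psi\,d\eta=\int\psi\,d\kappa\qquad\text{for all }\psi\in C^\infty(\R^k).\]
Then $\eta$ is absolutely continuous.
\end{claim}
\begin{proof}
Let $p_t$ be the heat kernel and set $\eta_t=p_t*\eta$ for $0<t\le1$. The hypothesis, applied to $\psi(y)=p_t(a-y)$, gives
\[\mathsf P(a)\nabla\eta_t(a)=-(p_t*\kappa)(a)+\int\big(\mathsf P(a)-\mathsf P(y)\big)\nabla p_t(a-y)\,d\eta(y).\]
We have $\int|y|^\alpha|\nabla p_t(y)|\,dy=Ct^{(\alpha-1)/2}$ and $\|\mathsf P^{-1}\|\le2$. Hence $\|\nabla\eta_t\|_{L^1}\le Ct^{(\alpha-1)/2}$. It follows that
\[\|\partial_t\eta_t\|_{L^1}=\Big\|\sum_i\partial_ip_{t/2}*\partial_i\eta_{t/2}\Big\|_{L^1}\le Ct^{\alpha/2-1},\]
which is integrable at $t=0$. So $\eta_t$ converges in $L^1$ as $t\to0$, and its limit is a density for $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sep}}
Let $\zeta\in C_c^\infty(Q)$ equal $1$ near $x_0$. For $1\le i,j\le k$ set
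\[Y_i=\zeta\,\partial_{a_i},\qquad\mathsf P_{ij}=da_j(P\partial_{a_i}).\]
The matrix $\mathsf P$ is H\"older continuous by \ref{A3}, and $\mathsf P(x_0)=I$. We may assume $Q'$ was chosen so small that $\|\mathsf P-I\|\le\frac12$ on it. If $\psi$ depends only on $a$ in $Q$, then $d\psi(PY_i)=\zeta\,(\mathsf P\nabla\psi)_i$.

Let $\vartheta$ be the image of $|\zeta\sigma|+\sum_i|\kappa_{Y_i}|$ in the space of plaques of $Q'$. Disintegrating over plaques, we write
\[\zeta\sigma=\int\eta_w\,d\vartheta(w),\qquad(\kappa_{Y_1},\dots,\kappa_{Y_k})=\int\kappa_w\,d\vartheta(w),\]
where $\eta_w$ and $\kappa_w$ are finite measures carried by $w\cap\overline Q$. The function $\theta$ in Claim \ref{clm:plaque} is arbitrary. So for each $\psi\in C^\infty(\R^k)$ we have
\[\int\mathsf P\nabla\psi\,d\eta_w=\int\psi\,d\kappa_w\]
for $\vartheta$-a.e.\ $w$. Using a countable $C^1$-dense family of functions $\psi$, we see that for $\vartheta$-a.e.\ $w$ this holds for all $\psi$ simultaneously.

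Identify such a plaque $w$ with a ball in $\R^k$ by means of the coordinate $a$. Restrict $\mathsf P|_w$ to a closed ball containing the supports, and extend it to $\R^k$ by composing with the nearest-point retraction. Claim \ref{clm:elliptic} then shows that $\eta_w$ is absolutely continuous with respect to the Lebesgue measure of $w$.

Let $\mathcal N$ be the Borel set of points whose forward orbit does not equidistribute to $m^+$. By \ref{A3} it is Lebesgue-null in every plaque, so $|\zeta\sigma|(\mathcal N)=0$. Since $x_0$ was arbitrary, $|\sigma|(\mathcal N)=0$. For $\psi\in C(M)$, invariance and dominated convergence now give
\[\int\psi\,d\sigma=\lim_{n\to\infty}\int\frac1n\sum_{i=0}^{n-1}\psi\circ f^i\,d\sigma=\sigma(M)\int\psi\,dm^+=0.\]
Hence $\sigma=0$. \qed

\section{Proof of Theorem \ref{thm:main}}

The set $\Rob(M)$ is $C^1$-open by definition, and $\An^\infty(M)$ is dense in $\An^r(M)$. It therefore suffices to show that every $f\in\An^\infty(M)$ is a $C^\infty$ limit of elements of $\Rob(M)$.

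Let $\mathcal V$ be the neighborhood of $f$ from \ref{A1}, and let $\mathcal V^\infty=\mathcal V\cap\Diff^\infty(M)$, with the $C^\infty$ topology. Let $\mathcal S$ be given by Proposition \ref{prop:rigid}. For $\sigma\in\mathcal S$ set
\[\mathcal Z_\sigma:=\Big\{f'\in\mathcal V^\infty\ \Big|\ \int\phi_{f'}\,d\sigma=0\Big\}.\]
This set is closed in $\mathcal V^\infty$ by \ref{A1}.

Suppose that $f_1$ is an interior point of $\mathcal Z_\sigma$. For $f'$ near $f_1$, the conjugacy from $f_1$ to $f'$ that is close to the identity is $h_{f'}\circ h_{f_1}^{-1}$. So the transitive diffeomorphism $f_1$ and the signed measure $(h_{f_1})_*\sigma$ satisfy the hypotheses of Proposition \ref{prop:sep}. We conclude that $\sigma=0$, contrary to the definition of $\mathcal S$. Thus each $\mathcal Z_\sigma$ is nowhere dense.

By the Baire category theorem, $\mathcal V^\infty\smallsetminus\bigcup_{\sigma\in\mathcal S}\mathcal Z_\sigma$ is dense in $\mathcal V^\infty$. Let $f'$ belong to this set. By Proposition \ref{prop:rigid}, $\phi_{f'}$ is rigid with respect to $f$. Equivalently, $\phi^u_{f'}$ is rigid with respect to $f'$. Claim \ref{clm:robust} then gives $f'\in\Rob(M)$. \qed

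\section{Proof of Theorems \ref{thm:crit} and \ref{thm:cons}}

When $M=\T^d$ we have $X=T_1=\T^d$ and $c=1$, and $\pi$ is a H\"older conjugacy. We show that a failure of $(*_1)$ then produces a linear relation among finitely many periodic orbits.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Take $\phi=\phi^u_f$. By \ref{A3}, the function $\Phi$ of \eqref{eq:Phi} is H\"older continuous. The numbers $\int\phi\,d\mu_O=\ell_f(O)/|O|$ are linearly independent over $\Q$, and in particular pairwise distinct. By Claims \ref{clm:robust}, \ref{clm:finite} and \ref{clm:tower}, it is enough to verify $(*_1)$.

Suppose that a sequence of automorphisms $B_n$ violates $(*_1)$. Pass to a subsequence and let $V_1,\dots,V_b$ be as in Claim \ref{clm:escape}. If $\chi\in\Z^d\smallsetminus\bigcup V_i$, then \ref{R2} and \eqref{eq:limit} give
\[\int\Phi\,d\nu_{\chi,z}=\int\Phi\,dm\qquad\text{for all }|z|<1.\]
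Applying \eqref{eq:deriv} with real and with imaginary $z$, we obtain
\begin{equation}\label{eq:vanish}
\Cov(\Phi,e_\chi)=0\qquad\text{for all }\chi\in\Z^d\smallsetminus(V_1\cup\dots\cup V_b).
\end{equation}

We remove the remaining frequencies by a convolution. The annihilator of $V_i\cap\Z^d$ is an $L$-invariant subtorus of positive dimension. Choose distinct primes $p_1,\dots,p_b$, and let $K_i$ be the group of $p_i$-torsion points of the $i$-th subtorus. Define
\[\sigma:=(\delta_0-m_{K_1})*\dots*(\delta_0-m_{K_b}),\qquad\Psi(x):=\int\Phi(x+y)\,d\sigma(y).\]
Then $\sigma$ is a finitely supported, symmetric, $L$-invariant signed measure with rational weights. Its Fourier transform $\widehat\sigma$ is $S$-invariant and vanishes on each $V_i\cap\Z^d$, in particular at $0$. The groups $K_i$ are non-trivial and have pairwise coprime orders, so their sum is direct. Hence
\[\sigma(\{0\})=\prod_{i=1}^b\Big(1-\frac1{|K_i|}\Big)\ne0.\]

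For every $\chi\in\Z^d$ we have
\[\Cov(\Psi,e_\chi)=\widehat\sigma(\chi)\Cov(\Phi,e_\chi)=0,\]
by \eqref{eq:vanish}. If $\Psi$ is $\alpha$-H\"older, its Fej\'er means converge to it in $C^{\alpha/2}$. So $\Cov(\Psi,\Psi)=0$ by the continuity in \ref{C1}. Also $\int\Psi\,dm=0$. By \ref{C1}, $\Psi$ is a coboundary, and so it vanishes at the fixed point $0$. That is,
\[\int\phi\,d\,\Pi\sigma=\int\Phi\,d\sigma=\Psi(0)=0.\]

Now $\Pi\sigma$ is a rational linear combination of finitely many measures $\mu_O$. It is non-zero, since it gives mass $\sigma(\{0\})$ to the fixed point $\pi(0)$. This contradicts the linear independence of the numbers $\ell_f(O)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
Only density requires proof. The $C^\infty$ diffeomorphisms preserving $\omega$ are dense among the $C^1$ diffeomorphisms preserving $\omega$, by Avila \cite{Av} for volume forms and by Zehnder \cite{Ze} for symplectic forms. So we may assume $r\ge2$.

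Let $f\in\An^r_\omega(\T^d)$ and let $\mathcal V$ be as in \ref{A1}. Given distinct periodic orbits $O_1,\dots,O_n$ of $f$ and non-zero integers $c_1,\dots,c_n$, consider the continuous function
\[\Delta(f')=\sum_{i=1}^nc_i\,\ell_{f'}(h_{f'}O_i)\]
on $\mathcal V\cap\An^r_\omega(\T^d)$. There are countably many such functions. By the Baire category theorem and Theorem \ref{thm:crit}, it suffices to show that the zero set of each has empty interior.

Fix $f'$ and a point $x\in h_{f'}O_1$, and let $k=\dim E^u_{f'}$. Let $J$ be the endomorphism of $T_x\T^d$ that equals $1/k$ on $E^u_{f'}(x)$ and $-1/(d-k)$ on $E^s_{f'}(x)$. It has trace zero. In the symplectic case the two subspaces are Lagrangian and $k=d/2$, so $J$ is infinitesimally symplectic.

Work in a chart at $x$ in which $\omega$ is constant, and cut off a primitive of the contraction of $\omega$ with the linear vector field $J$. This gives a smooth $\omega$-preserving vector field $Y$ with $Y(x)=0$ and $DY(x)=J$, whose support contains no other point of the orbits $h_{f'}O_i$. For small $t$, the diffeomorphism $Y^t\circ f'$ has these same periodic orbits, with the same invariant splittings along them. Its unstable Jacobian is multiplied by $e^t$ along the first orbit and is unchanged along the others. Hence
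\[\Delta(Y^t\circ f')=\Delta(f')+c_1t,\]
and so $\Delta$ does not vanish identically on any neighborhood of $f'$.
\end{proof}

\end{document}
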